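\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cal}{\mathcal}
\newcommand{\M}{\mathfrak{M}}
\DeclareMathOperator{\lcm}{lcm}

\title[Sets of Large Complexity]
{Expansions of the Ordered Group of Integers by Sets of Large Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an expansion of $(\Z,+,<)$ defines multiplication if and only if it defines a set of positive topological entropy. No subexponential lower bound on the number of subwords can take the place of positive entropy. We also prove that if such an expansion has a decidable theory, then each of its definable sets has at most $2^{n^{o(1)}}$ subwords of length $n$. As an application, Presburger arithmetic becomes undecidable when it is expanded by any set of primes, or of sums of two squares, whose reciprocals have a divergent sum.
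\end{abstract}

\maketitle

\section{Introduction}

We consider the structures $(\Z,+,<,A)$ with $A\subseteq\Z$, and ask how much of their behavior is decided by the function
\[
 p_A(n):=\Big|\big\{(A-s)\cap[0,n):s\in\Z\big\}\Big|.
\]
This is the \emph{subword complexity} of $A$. The limit of $\frac1n\log p_A(n)$ is the (topological) \emph{entropy} of $A$. For a nonempty family $\Cal F$ of subsets of $\Z$, we define $p_{\Cal F}$ and the entropy of $\Cal F$ by counting the sets $(F-s)\cap[0,n)$ with $F\in\Cal F$ and $s\in\Z$.

The Beatty sets $P_r=\{\lfloor nr\rfloor:n\neq0\}$, with $r>1$ irrational, lie at the low end of this scale: they come from Sturmian words and have linear complexity. G\"unayd\i n and \"Ozsahakyan \cite{GO} showed that $(\Z,+,P_r)$ defines neither the ordering nor multiplication, while the positive half of $P_r$ does define the ordering. Even with the ordering, the theory is decidable for quadratic $r$; see \cite{Sturmian}. Automatic sets also have linear complexity and give decidable theories (\cite{AS,BHMV}).

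Much less is known in general at the other end. The square-free integers define multiplication in the presence of the ordering (\cite{BT}). Bateman, Jockusch and Woods \cite{BJW} deduced the same for the primes from Dickson's conjecture, and Nieuwveld \cite{Nieuwveld} has recently proved undecidability for the primes unconditionally. Karimov, Nieuwveld and Ouaknine \cite{KNO} put forward the problem of deciding which predicates give a decidable expansion as the basic one in this area. Building on \cite{HS}, they settle many cases, each time starting from a number theoretic result saying that prescribed patterns occur.

We show that it is enough to count the patterns, without knowing which ones occur. Our first result characterizes the expansions that define multiplication.

\begin{theorem}\label{th_1}
Let $\M$ be an expansion of $(\Z,+,<)$. The following are equivalent.
\begin{enumerate}
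 \item Multiplication is definable in $\M$.
 \item Some subset of $\Z$ definable in $\M$ has positive entropy.
 \item Some family of subsets of $\Z$ definable in $\M$ has positive entropy.
\end{enumerate}
\end{theorem}

The ordering is needed here: the square-free integers have positive entropy (\cite{Peckner}), and the expansion of $(\Z,+)$ by them is decidable (\cite{BT}). The exponential rate is needed as well.

\begin{theorem}\label{th_2}
Let $\varepsilon(n)>0$ tend to $0$. There is $A\subseteq\N$ such that $p_A(n)\geq2^{\varepsilon(n)n}$ for all large $n$, and $(\Z,+,<,A)$ does not define multiplication.
\end{theorem}

Undecidability, however, begins far below the exponential rate.

\begin{theorem}\label{th_3}
Let $\M$ be an expansion of $(\Z,+,<)$ with a decidable theory, and let $\Cal F$ be a family of subsets of $\Z$ definable in $\M$. Then there is $\gamma<1$ such that
\[
 \log p_{\Cal F}(n)\leq 2^{(\log n)^\gamma}
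\]
for all large $n$. In particular, if $p_A(n)\geq2^{n^\alpha}$ for some $\alpha>0$ and infinitely many $n$, then the theory of $(\Z,+,<,A)$ is undecidable.
\end{theorem}

Apart from the easy case where every word occurs in $A$, we know of no earlier result that obtains undecidability from a lower bound on $p_A$ alone. We do not know whether the bound in Theorem~\ref{th_3} is optimal. Decidable examples of arbitrarily high polynomial complexity exist, and we leave the range in between open.

Lower bounds for complexity are cheap in number theory, since an \emph{upper} bound sieve shows that no single pattern is frequent. This gives the following.

\begin{theorem}\label{th_4}
Let $A\subseteq\N_+$ consist of primes, or of sums of two squares. Suppose that there is $C$ such that $|A\cap[1,N]|\geq N/(\log N)^C$ for infinitely many $N$; this holds whenever $\sum_{a\in A}1/a=\infty$. Then the theory of $(\Z,+,<,A)$ is undecidable.
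\end{theorem}

When $A$ is the set of all primes, this is the theorem of \cite{Nieuwveld}. It also applies to the primes in $P_r$, to the Chen primes, and to the set of all sums of two squares.

\medskip\noindent
Theorems~\ref{th_1} and~\ref{th_3} have a common proof. The positions at which the words of a large set branch are plentiful, but they need not be definable, and changing a word at one of them may force changes elsewhere. We find six words that differ from one another only in a controlled way on a succession of intervals. The distances between their first differences on those intervals form a finite sequence, and one formula reads this sequence, whatever its length.

\medskip\noindent
Section~\ref{words_section} contains two lemmas on branching positions. The six words are constructed in Section~\ref{ladders_section}, by a pigeonhole argument in the spirit of \cite{KST} and \cite{Erdos}. In Section~\ref{expanding_section} we prove Theorems~\ref{th_1} and~\ref{th_3}. The last steps there are not new: it is classical that quantifying over finite sets defines divisibility (see \cite{Bes}), and a passage from arbitrary order patterns to undecidability appears in \cite{KNO}. Theorem~\ref{th_4} is proved in Section~\ref{sifted_section}, and Theorem~\ref{th_2} in Section~\ref{no_mult_section}.

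\medskip\noindent
\emph{Notations and Conventions.} We write $\N=\{0,1,2,\dots\}$ and $\N_+=\{1,2,\dots\}$. Intervals consist of integers, and $\log$ is the logarithm to base $2$. A \emph{word} of length $n$ is a function from $[0,n)$ to $\{0,1\}$; we identify it with a subset of $[0,n)$.

\medskip\noindent
A \emph{definable family} has the form $\{F_a:a\in\Z^r\}$, where $\{(x,a):x\in F_a\}$ is definable. Every integer is definable in $(\Z,+,<)$, so parameters make no difference. For $A\subseteq\N$, all our results may equally be stated for $(\N,+,A)$.

\section{Words and Their Branching Positions}\label{words_section}

In this section and the next, $\Cal F$ is an arbitrary nonempty family of subsets of $\Z$. Let $\Cal L_n$ be the set of words $(F-s)\cap[0,n)$ with $F\in\Cal F$ and $s\in\Z$, and let $\Cal L=\bigcup_n\Cal L_n$. We put
\[
 p(n):=|\Cal L_n|\quad\text{and}\quad H(n):=\log p(n).
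\]
A subword of a word in $\Cal L$ is again in $\Cal L$, and each word in $\Cal L$ extends to a longer one. Hence $H$ is nondecreasing and subadditive, and $H(n)\leq n$. By subadditivity, the entropy $h$ of $\Cal F$ exists and equals $\inf_nH(n)/n$.

\medskip\noindent
Let $\Cal P\subseteq\Cal L_x$. A \emph{branching position} of $\Cal P$ is the first position at which some two distinct words of $\Cal P$ differ. We denote the set of branching positions by $B(\Cal P)$. A word of $\Cal P$ is determined by its restriction to $B(\Cal P)$.

\begin{definition}
Let $\eta,g>0$. A set $\Cal P$ is \emph{$(\eta,g)$-large} if there is $x\in\N_+$ such that $\Cal P\subseteq\Cal L_x$ and
\[
 \log|\Cal P|\geq\eta x+g.
\]
A set $R\subseteq\N_+$ is \emph{$(\eta,g)$-unavoidable} if every $(\eta,g)$-large set has branching positions $u<v$ with $v-u\in R$.
\end{definition}

\noindent
We need two kinds of unavoidable sets. The first gives distances up to a bounded factor.

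\begin{lemma}\label{multiples}
Let $d,Q\in\N_+$ with $d\leq g$ and $Q\geq1/\eta$. Then $\{d,2d,\dots,Qd\}$ is $(\eta,g)$-unavoidable.
\end{lemma}

\begin{proof}
Let $\Cal P\subseteq\Cal L_x$ be $(\eta,g)$-large and $B=B(\Cal P)$. Since $|\Cal P|\leq2^{|B|}$, we have $|B|\geq\eta x+g$. The sets $B,B+d,\dots,B+Qd$ lie in $[0,x+Qd)$, and
\[
 (Q+1)|B|\geq(Q+1)\eta x+(Q+1)g>x+Qd.
\]
So two of them intersect.
\end{proof}

\noindent
The second gives only the order of magnitude of a distance, but it remains useful when $\eta$ is very small.

\begin{lemma}\label{ranges}
Let $0<\lambda'<\lambda$ be integers with $H(\lambda')\leq\eta\lambda$ and $H(\lambda')<g$. Then $[\lambda',\lambda)$ is $(\eta,g)$-unavoidable.
\end{lemma}

\begin{proof}
Let $\Cal P\subseteq\Cal L_x$, and suppose that no two of its branching positions differ by an element of $[\lambda',\lambda)$. Cut $[0,x)$ into $\lceil x/\lambda\rceil$ intervals with at most $\lambda$ elements each. Two branching positions in the same interval differ by less than $\lambda'$. Thus $B(\Cal P)$ is covered by $\lceil x/\lambda\rceil$ subintervals of $[0,x)$ with at most $\lambda'$ elements each. A word of $\Cal P$ is determined by its subwords on these subintervals. Therefore
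\[
 \log|\Cal P|\leq\Big(\frac x\lambda+1\Big)H(\lambda')<\eta x+g,
\]
and $\Cal P$ is not $(\eta,g)$-large.
\end{proof}

\section{Ladders}\label{ladders_section}

The construction in this section uses a decreasing sequence of lengths. At each length there should be far fewer words than we can afford to discard at the previous one.

\begin{definition}\label{ladder_def}
Let $\eta>0$ and $k\in\N_+$. An \emph{$(\eta,k)$-ladder} is a sequence $\ell_0>\ell_1>\dots>\ell_k$ of positive integers, each dividing the one before it, such that $H(\ell_0)\geq2\eta\ell_0$ and
\begin{equation}\label{ladder_eq}
 1+\log\ell_0+6H(\ell_{i+1})\leq g_i\qquad\text{for }0\leq i<k,
\end{equation}
where $g_i:=\eta\ell_i/(4k)$.
\end{definition}

\medskip\noindent
A \emph{block} is a sextuple $(w^1,\dots,w^6)$ of words of a common length, called its \emph{rows}. Blocks are concatenated row by row. For sets $\Cal G$ and $\Cal G'$ of blocks, $\Cal G\Cal G'$ is the set of concatenations of a block from $\Cal G$ with a block from $\Cal G'$.

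\begin{proposition}\label{main_prop}
Let $\ell_0,\dots,\ell_k$ be an $(\eta,k)$-ladder and $1\leq j\leq k$. Let $\Cal G_1,\dots,\Cal G_j$ be sets of blocks. Suppose that for every $(\eta,g_{j-1})$-large set $\Cal P$, each $\Cal G_i$ contains a block with all rows in $\Cal P$. Then $\Cal G_1\cdots\Cal G_j$ contains a block with all rows in $\Cal L$.
\end{proposition}

\begin{proof}
Put $\eta_i=(2-i/k)\eta$, so that $\eta_i\geq\eta$ for $i\leq k$. We prove the following for $i=j,j-1,\dots,0$.

\medskip
\begin{itemize}
\item[$(*)_i$] If $\Cal W\subseteq\Cal L_{\ell_i}$ and $\log|\Cal W|\geq\eta_i\ell_i$, then $\Cal G_{i+1}\cdots\Cal G_j$ contains a block whose rows are prefixes of words in $\Cal W$.
\end{itemize}

\medskip\noindent
The proposition is $(*)_0$ applied to $\Cal W=\Cal L_{\ell_0}$. In $(*)_j$ the product is empty, and the block of length $0$ is as required.

\medskip\noindent
Let $i<j$, assume $(*)_{i+1}$, and let $\Cal W$ be as in $(*)_i$. Write
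\[
 \ell=\ell_{i+1},\quad K=\ell_i/\ell,\quad D=2^{\eta_{i+1}\ell},\quad G=2^{2g_i}.
\]
For $0\leq r\leq K$, let $\Cal W_r$ be the set of prefixes of length $r\ell$ of the words in $\Cal W$. For $r<K$ and $w\in\Cal W_r$, let
\[
 \Cal E(w):=\{w':ww'\in\Cal W_{r+1}\}\subseteq\Cal L_\ell,
\]
and call $w$ \emph{rich} if $|\Cal E(w)|\geq D$.

\medskip\noindent
We claim that for some $r<K$ the set $\Cal W_r$ has at least $GD^r$ rich elements. Otherwise
\[
 |\Cal W_{r+1}|\leq D|\Cal W_r|+GD^rp(\ell)\qquad\text{for all }r<K.
\]
Since $|\Cal W_0|=1$ and $D\geq1$, induction gives $|\Cal W_r|\leq D^r(1+rGp(\ell))$. In particular $|\Cal W|\leq2Kp(\ell)GD^K$. By \eqref{ladder_eq} we have $2Kp(\ell)\leq2^{g_i}$, so
\[
 \log|\Cal W|\leq\eta_{i+1}\ell_i+3g_i<\eta_{i+1}\ell_i+4g_i=\eta_i\ell_i.
\]
This contradiction proves the claim. Fix such an $r$. We have $r\geq1$, because $G>1=|\Cal W_0|$.

\medskip\noindent
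For each rich $w\in\Cal W_r$, the statement $(*)_{i+1}$ provides a block $t_w$ in $\Cal G_{i+2}\cdots\Cal G_j$ whose rows are prefixes of words in $\Cal E(w)$. This block has length at most $\ell$ and its rows are in $\Cal L$. By \eqref{ladder_eq}, the number of such blocks is at most
\[
 (\ell+1)p(\ell)^6\leq2\ell_0\,p(\ell)^6\leq2^{g_i}.
\]
Hence there are a block $t$ and a set $\Cal P\subseteq\Cal W_r$ of rich words such that $t_w=t$ for all $w\in\Cal P$, and
\[
 \log|\Cal P|\geq\log(GD^r)-g_i=\eta_{i+1}r\ell+g_i\geq\eta r\ell+g_{j-1}.
\]
So $\Cal P$ is $(\eta,g_{j-1})$-large, and there is a block $b\in\Cal G_{i+1}$ with all rows in $\Cal P$. Each row of $t$ is a prefix of a word in $\Cal E(w)$ for \emph{every} $w\in\Cal P$. Therefore each row of $bt$ is a prefix of a word in $\Cal W$, which proves $(*)_i$.
\end{proof}

\medskip\noindent
It remains to find ladders. With positive entropy, the same $\eta$ serves for every $k$.

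\begin{lemma}\label{ladder_entropy}
Suppose that $\Cal F$ has entropy $h>0$. For every $k\in\N_+$ there are $(h/2,k)$-ladders with $g_{k-1}$ arbitrarily large.
\end{lemma}

\begin{proof}
Let $\eta=h/2$ and $\ell_i=T^{k+1-i}$ for an integer $T\geq2$. Then $H(\ell_0)\geq h\ell_0=2\eta\ell_0$. For $i<k$ we have $\ell_i\geq T^2$, and the left side of \eqref{ladder_eq} is at most $1+(k+1)\log T+6\ell_i/T$. So \eqref{ladder_eq} holds when $T$ is large. Finally $g_{k-1}=\eta T^2/(4k)$.
\end{proof}

\noindent
If $\eta$ is allowed to depend on $k$, a much slower growth is enough.

\begin{lemma}\label{ladder_slow}
Suppose that for every $\gamma<1$ there are infinitely many $n$ with $H(n)>2^{(\log n)^\gamma}$. Then for every $k\in\N_+$ there is an $(\eta,k)$-ladder for some $\eta>0$.
\end{lemma}

\begin{proof}
The assumption forces $p(1)=2$. So $f(t):=\log H(2^t)$ is defined for $t\in\N$, and $f(0)=0$. Put $\delta=1/(8k)$ and $\gamma=1-\delta$. If $\gamma<\gamma'<1$, then the assumption for $\gamma'$ and the monotonicity of $H$ give $f(t)\geq(t-1)^{\gamma'}$ for infinitely many $t$. Hence $f(t)-t^\gamma$ is not bounded above, and there are arbitrarily large $t$ with
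\[
 f(t)-t^\gamma\geq f(s)-s^\gamma\qquad\text{for }s=0,1,\dots,t.
\]
Fix such a $t$, large in terms of $k$. Then $f(t)\geq t^\gamma$, and by the mean value theorem
\begin{equation}\label{drop_eq}
 f(t)-f(t-a)\geq t^\gamma-(t-a)^\gamma\geq\gamma t^{-\delta}a\qquad\text{for }a=0,1,\dots,t.
\end{equation}

\medskip\noindent
Let $b=\lceil t^{2\delta}\rceil$, $a_0=0$, and $a_i=b^i$ for $1\leq i\leq k$. Note that $a_k\leq2^kt^{1/4}<t$. Define
\[
 \ell_i=2^{t-a_i}\quad\text{and}\quad\eta=\frac{H(\ell_0)}{2\ell_0},\quad\text{so that}\quad g_i=\frac{2^{f(t)-a_i}}{8k}.
\]
Only \eqref{ladder_eq} needs checking. For $i<k$, the inequality \eqref{drop_eq} gives
\[
 f(t)-f(t-a_{i+1})\geq\gamma t^\delta b^i\geq a_i+\log(96k),
\]
which says that $6H(\ell_{i+1})\leq g_i/2$. Moreover $\gamma\geq7/8$, so
\[
 \frac{g_i}2\geq\frac{2^{t^\gamma-a_k}}{16k}\geq1+t=1+\log\ell_0.\qedhere
\]
\end{proof}

\section{Expanding the Ordered Group of Integers}\label{expanding_section}

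Now let $\M$ be an expansion of $(\Z,+,<)$, and suppose that $\Cal F=\{F_a:a\in\Z^r\}$ is definable in $\M$.

\medskip\noindent
A \emph{code} is a tuple $c=(a_1,s_1,\dots,a_6,s_6,y)$ with $a_i\in\Z^r$, $s_i\in\Z$ and $y\in\N$. It determines the block with rows $w^i=(F_{a_i}-s_i)\cap[0,y)$. Every block with all rows in $\Cal L$ is obtained in this way. Consider the symmetric differences
\[
 X=w^1\mathbin\triangle w^2,\qquad Y=w^3\mathbin\triangle w^4,\qquad S=w^5\mathbin\triangle w^6.
\]
Let $U_c$ be the set of $u\in X$ such that
\begin{itemize}
 \item for some $z\in S$, the least element of $X$ greater than $z$ is $u$, and
 \item some element of $Y$ is greater than $u$.
\end{itemize}
For $u\in U_c$, let $\sigma_c(u)$ be the least $d>0$ with $u+d\in Y$.

\medskip\noindent
The set $U_c$ is always finite. The relations $u\in U_c$ and $\sigma_c(u)=d$ are definable in $\M$, with $c$ among the variables. If $u_1<\dots<u_m$ are the elements of $U_c$, we say that $c$ \emph{codes} the sequence $(\sigma_c(u_1),\dots,\sigma_c(u_m))$.

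\begin{proposition}\label{coding_prop}
Let $\ell_0,\dots,\ell_k$ be an $(\eta,k)$-ladder, and let $m\in\N_+$ with $2m\leq k$. If $R_1,\dots,R_m$ are $(\eta,g_{2m-1})$-unavoidable, then some sequence in $R_1\times\dots\times R_m$ is coded.
\end{proposition}

\begin{proof}
Call a block a \emph{separator} if $w^1=w^2$, $w^3=w^4$ and $w^5\neq w^6$. Call it a \emph{carrier of $d$} if $w^5=w^6$ and there is $u$ such that $w^1,w^2$ first differ at $u$ and $w^3,w^4$ first differ at $u+d$. For $1\leq i\leq m$, let $\Cal G_{2i-1}$ be the set of separators, and let $\Cal G_{2i}$ be the set of carriers of elements of $R_i$.

\medskip\noindent
Let $\Cal P$ be $(\eta,g_{2m-1})$-large. It has at least two elements, so there is a separator with rows in $\Cal P$. Since $R_i$ is unavoidable, there is also a block in $\Cal G_{2i}$ with rows in $\Cal P$. By Proposition~\ref{main_prop}, some block in $\Cal G_1\cdots\Cal G_{2m}$ is determined by a code $c$.

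\medskip\noindent
The factors of this block occupy consecutive intervals
\[
 J_1<I_1<J_2<I_2<\dots<J_m<I_m,
\]
with a separator on $J_i$ and a carrier of some $d_i\in R_i$ on $I_i$. The set $S$ meets every $J_i$ and no $I_i$, while $X$ and $Y$ meet every $I_i$ and no $J_i$. Hence $U_c$ consists of the numbers $u_i=\min(X\cap I_i)$. As $\min(Y\cap I_i)=u_i+d_i$, we get $\sigma_c(u_i)=d_i$.
\end{proof}

\subsection{Multiplication}
We are now in a position to prove the first theorem.

\begin{proof}[Proof of Theorem~\ref{th_1}]
Let $A\subseteq\N$ be a computable set whose characteristic sequence contains every word. It has entropy $1$ and is definable in $(\Z,+,\cdot,<)$. So (1) implies (2), and (2) trivially implies (3).

\medskip\noindent
Suppose that the definable family $\Cal F$ has entropy $h>0$, and put $Q=\lceil2/h\rceil$. For a code $c$ and $d\in\N_+$, let
\[
 M(c,d):=\N\cap\Big\{\frac{Q!}{q}\,\sigma_c(u)-jd:\ u\in U_c,\ 1\leq q\leq Q,\ 0\leq j\leq Q!\Big\}.
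\]
Since $Q$ is fixed, the relation $x\in M(c,d)$ is definable. We claim that for $d\in\N_+$ and $x\in\N$, the number $d$ divides $x$ if and only if there is a code $c$ such that

\medskip
\begin{itemize}
\item[$(\dagger)$] $x\in M(c,d)$, and $z-d\in M(c,d)$ whenever $z\in M(c,d)$ and $0<z\leq x$.
\end{itemize}

\medskip\noindent
Assume $(\dagger)$. Starting from $x$, subtract $d$ as long as the result is positive. All the numbers obtained are in $M(c,d)\subseteq\N$, so the last one is $0$. Thus $d$ divides $x$.

\medskip\noindent
Conversely, let $d$ divide $x$ and put $m=x+1$. By Lemma~\ref{ladder_entropy} there is an $(h/2,2m)$-ladder with $g_{2m-1}\geq md$. By Lemma~\ref{multiples}, the sets
\[
 R_i=\{id,2id,\dots,Qid\},\qquad1\leq i\leq m,
\]
are $(h/2,g_{2m-1})$-unavoidable. Proposition~\ref{coding_prop} gives a code $c$ for a sequence $(q_iid)_{1\leq i\leq m}$ with $1\leq q_i\leq Q$. Every element of $M(c,d)$ is then a multiple of $d$. Taking $q=q_i$ in the definition, we see that $M(c,d)$ contains $(Q!\,i-j)d$ for $1\leq i\leq m$ and $0\leq j\leq Q!$. So it contains all multiples of $d$ in $[0,x]$, and $(\dagger)$ holds.

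\medskip\noindent
Hence divisibility is definable, and with it the least common multiple. The identities $x^2=\lcm(x,x+1)-x$ for $x>0$ and $2xy=(x+y)^2-x^2-y^2$ now define multiplication.
\end{proof}

\subsection{Undecidability}
To a code $c$ and an element $v\in U_c$ we attach a finite directed graph $\Gamma_{c,v}$, in which loops are allowed. Its vertex set is
\[
 V=\{a\in U_c:a\leq v\}.
\]
Say that $u\in U_c\setminus V$ \emph{points to} $a\in V$ if $\sigma_c(a)<\sigma_c(u)$ and no $a'\in V$ satisfies $\sigma_c(a)<\sigma_c(a')<\sigma_c(u)$. The pair $(a,b)$ is an edge if there are three consecutive elements $u<u'<u''$ of $U_c\setminus V$ such that $u$ points to no vertex, $u'$ points to $a$, and $u''$ points to $b$. The vertices and edges are defined by formulas that do not depend on $c$ and $v$.

\begin{proposition}\label{graphs_prop}
Suppose that for every $\gamma<1$ there are infinitely many $n$ with $\log p_{\Cal F}(n)>2^{(\log n)^\gamma}$. Then every nonempty finite directed graph is isomorphic to some $\Gamma_{c,v}$.
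\end{proposition}

\begin{proof}
Take a directed graph on $\{1,\dots,s\}$. Let $\rho_1,\dots,\rho_m$ be the sequence that begins with $2,4,\dots,2s$, and continues with the three terms
\[
 1,\quad2a+1,\quad2b+1
\]
for each edge $(a,b)$ in turn. Put $k=2m+2s+1$, and take an $(\eta,k)$-ladder from Lemma~\ref{ladder_slow}. For $2m\leq i<k$, the inequality \eqref{ladder_eq} gives
\[
 H(\ell_{i+1})<g_i\leq\min\{\eta\ell_i,\,g_{2m-1}\}.
\]
By Lemma~\ref{ranges}, the $2s+1$ disjoint intervals $[\ell_{i+1},\ell_i)$ with $2m\leq i<k$ are $(\eta,g_{2m-1})$-unavoidable. List them in increasing order as $T_1<T_2<\dots<T_{2s+1}$.

\medskip\noindent
By Proposition~\ref{coding_prop} there is a code $c$ with $U_c=\{u_1<\dots<u_m\}$ and $\sigma_c(u_i)\in T_{\rho_i}$ for every $i$. Let $v=u_s$, so that the vertices of $\Gamma_{c,v}$ are $u_1,\dots,u_s$. Let $i>s$. If $\rho_i=1$, then $u_i$ points to no vertex. If $\rho_i=2a+1$ with $a\geq1$, then $u_i$ points to $u_a$ and to no other vertex. Therefore $a\mapsto u_a$ is the required isomorphism.
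\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_3}]
Suppose that there is no such $\gamma$, so that Proposition~\ref{graphs_prop} applies. Given a sentence $\varphi$ with one binary relation symbol, we can effectively write down a sentence of $\M$ saying that $\Gamma_{c,v}\models\varphi$ for some code $c$ and some $v\in U_c$. The graphs $\Gamma_{c,v}$ are finite, and every nonempty finite graph is among them. So this sentence holds in $\M$ exactly when $\varphi$ has a finite model. By Trakhtenbrot's theorem \cite{Trakhtenbrot}, the set of such $\varphi$ is undecidable. Hence so is the theory of $\M$.

\medskip\noindent
The last assertion of the theorem follows, as $2^{(\log n)^\gamma}=n^{o(1)}$ for $\gamma<1$.
\end{proof}

\section{Sifted Sets}\label{sifted_section}

In this section $q$ denotes a prime.

\begin{definition}
A set $A\subseteq\N_+$ is \emph{sifted} if there is a set $\Pi$ of primes, of positive lower density within the primes, with the following property: if $q\in\Pi$ divides $a\in A$, then $a=q$ or $q^2$ divides $a$.
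\end{definition}

\noindent
A set of primes is sifted, with $\Pi$ the set of all primes. A set of sums of two squares is sifted, with $\Pi$ the set of primes congruent to $3$ modulo $4$.

\begin{proposition}\label{sifted_prop}
Let $A$ be sifted and $C\geq1$. Suppose that $|A\cap[1,N]|\geq N/(\log N)^C$ for infinitely many $N$. Then, with $\alpha=1/(2C+3)$, we have $p_A(n)\geq2^{n^\alpha}$ for infinitely many $n$.
\end{proposition}

\begin{proof}
Take a large $N$ as in the assumption, and put
\[
 k=\big\lfloor(\log N)^{1/2}\big\rfloor,\qquad n=\big\lceil(\log N)^{C+1}\big\rceil.
\]
Cover $[1,N]$ by $\lceil N/n\rceil$ disjoint intervals $(s,s+n]$ with $0\leq s<N$. Those that contain fewer than $k$ elements of $A$ account for at most $2kN/n$ elements, which is less than half of $|A\cap[1,N]|$. So at least $N/(2n^2)$ of the intervals contain $k$ or more elements of $A$.

\medskip\noindent
It therefore suffices to prove that for every $E\subseteq[1,n]$ with $|E|=k$,
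\begin{equation}\label{sieve_eq}
 \big|\{s\in[0,N):s+E\subseteq A\}\big|\leq3Ne^{-k/4}.
\end{equation}
Indeed, this yields $p_A(n)\geq e^{k/4}/(6n^2)$, which exceeds $2^{n^\alpha}$ for large $N$. We prove \eqref{sieve_eq} by Brun's pure sieve (see \cite{HR}).

\medskip\noindent
By partial summation, there is $b\in\N_+$, depending only on $\Pi$, such that for large $n$ the reciprocals of the primes in $\Pi\cap(n,n^b]$ have sum at least $1$. Choose a subset $\Pi'$ of these primes whose reciprocals have sum between $1/2$ and $1$. For $q\in\Pi'$, let $\Omega_q$ be the set of residues $s$ modulo $q^2$ such that, for some $a\in E$, the number $s+a$ is divisible by $q$ but not by $q^2$. The elements of $E$ are distinct modulo $q$, so $|\Omega_q|=k(q-1)$. Put
\[
 \pi_q=\frac{|\Omega_q|}{q^2}\quad\text{and}\quad\mu=\sum_{q\in\Pi'}\pi_q;\quad\text{then}\quad\frac k4\leq\mu\leq k.
\]
If $s\geq n^b$ and $s+E\subseteq A$, then $s$ avoids $\Omega_q$ for every $q\in\Pi'$.

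\medskip\noindent
Let $r=8k$. For $T\subseteq\Pi'$ with $|T|\leq r$, the Chinese remainder theorem shows that the number of $s\in[0,N)$ lying in $\Omega_q$ for all $q\in T$ differs from $N\prod_{q\in T}\pi_q$ by at most $n^{2br}$. There are at most $n^{2br}$ such sets $T$. Let $\tau_j$ be the $j$-th elementary symmetric function of the $\pi_q$. As $r$ is even, Bonferroni's inequality bounds the number of $s\in[0,N)$ avoiding all the $\Omega_q$ by
\[
 N\sum_{j=0}^r(-1)^j\tau_j+n^{4br}.
\]
The opposite Bonferroni inequality, for independent events of probabilities $\pi_q$, gives
\[
 \sum_{j=0}^r(-1)^j\tau_j\leq\prod_{q\in\Pi'}(1-\pi_q)+\tau_{r+1}\leq e^{-\mu}+\Big(\frac{e\mu}{r+1}\Big)^{r+1}\leq2e^{-k/4}.
\]
Finally $n^{4br}+n^b\leq\sqrt N\leq Ne^{-k/4}$ for large $N$, and \eqref{sieve_eq} follows.
\end{proof}

\noindent
Together with Theorem~\ref{th_3}, this gives a more general form of Theorem~\ref{th_4}.

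\begin{corollary}
Let $A$ be sifted. If there is $C$ with $|A\cap[1,N]|\geq N/(\log N)^C$ for infinitely many $N$, then the theory of $(\Z,+,<,A)$ is undecidable. This is the case when $\sum_{a\in A}1/a=\infty$.
\end{corollary}

\begin{proof}
For the second assertion, note that the sum converges if $|A\cap[1,N]|<N/(\log N)^2$ for all large $N$.
\end{proof}

\section{No Multiplication}\label{no_mult_section}

Schulz \cite{Schulz} used the smallness of iterated sumsets to show that sets of powers do not define multiplication. The next proposition rests on the same idea; we give a direct proof by an automorphism.

\begin{proposition}\label{no_mult_prop}
Let $A\subseteq\Z$. Suppose that each positive integer divides all but finitely many elements of $A$. Then multiplication is not definable in $(\Z,+,<,A)$.
\end{proposition}

\begin{proof}
For $s\in\N_+$, let $\Sigma_s$ be the set of sums of $s$ elements of $A\cup(-A)\cup\{0\}$. By assumption, $A\cup\{0\}$ is compact in the group $\widehat\Z$ of profinite integers. So for each $c\in\N$, the set $\Sigma_s+[-sc,sc]$ is countable and compact in $\widehat\Z$. Since $\widehat\Z$ is torsion-free, the preimage of this set under multiplication by a positive integer is countable and closed. The complement of finitely many such preimages is open and nonempty, so it contains an integer. Thus for all $s$ and $c$ there is $x\in\Z$ with
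\begin{equation}\label{avoid_eq}
 jx\notin\Sigma_s+[-sc,sc]\qquad\text{for }j=1,\dots,s.
\end{equation}

\medskip\noindent
Let $(Z,+,\cdot,<,A^*)$ be an $\aleph_1$-saturated elementary extension of $(\Z,+,\cdot,<,A)$. Take $c>0$ in $Z$ divisible by every element of $\N_+$. Let $C$ be the smallest convex subgroup of $Z$ containing $c$, and let $D$ be the subgroup generated by $C$ and $A^*$. By \eqref{avoid_eq} and saturation, there is $x\in Z$ that has infinite order modulo $D$. The group $\Q c\subseteq C$ is divisible, so there is a homomorphism $\theta:Z\to\Q c$ that vanishes on $D$ and sends $x$ to $c$.

\medskip\noindent
Let $\psi(y)=y+\theta(y)$. As $\theta\circ\theta=0$, this is an automorphism of $(Z,+)$, and it fixes $D$ pointwise. It preserves the ordering, because it fixes $C$ and moves every other element by an element of $C$. So $\psi$ is an automorphism of $(Z,+,<,A^*)$.

\medskip\noindent
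If multiplication were definable, we would have $\psi(cx)=\psi(c)\psi(x)=c(x+c)$. This says that $\theta(cx)=c^2$, which is impossible since $c^2\notin C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_2}]
For large $n$, let $j(n)$ be the largest $j\leq n$ with $j!\,\varepsilon(n)\leq1$. Then $j(n)$ tends to infinity, and the set $[0,n)\cap j(n)!\,\Z$ has at least $2^{\varepsilon(n)n}$ subsets. For each large $n$ and each of these subsets $E$, choose a positive multiple $s_{n,E}$ of $j(n)!$, in such a way that the intervals $[s_{n,E},s_{n,E}+n)$ are pairwise disjoint. Let $A$ be the union of the sets $s_{n,E}+E$. Then $p_A(n)\geq2^{\varepsilon(n)n}$ for all large $n$, and Proposition~\ref{no_mult_prop} applies to $A$.
\end{proof}

\noindent
Taking $\varepsilon(n)=n^{-1/2}$, we get an expansion that does not define multiplication but is undecidable by Theorem~\ref{th_3}. So the conclusions of Theorems~\ref{th_1} and~\ref{th_3} are different in strength.

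\medskip\noindent
\emph{Remark.} No fixed polynomial can replace the bound in Theorem~\ref{th_3}. For $k\in\N_+$, let $A_k$ be the set of all numbers $2^y+a_i$, where $y=2^{a_1}+\dots+2^{a_k}$ with $0\leq a_1<\dots<a_k$, and $1\leq i\leq k$. This set is definable in $(\N,+,x\mapsto2^x)$, whose theory is decidable by a theorem of Sem\"enov \cite{Semenov}. If $n/2\leq a_k<n$, then $(A_k-2^y)\cap[0,n)=\{a_1,\dots,a_k\}$. Hence $p_{A_k}(n)$ is at least a positive constant times $n^k$ for large $n$.

\medskip\noindent
{\it Question.} Suppose that the theory of $(\Z,+,<,A)$ is decidable. Must $p_A$ be bounded by a polynomial? A positive answer would give undecidability for the Liouville function, whose complexity is superpolynomial by \cite{MRTTZ}.

\end{document}
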